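# Convergence of geodesic length in Euclidean first-passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hammersley and Welsh asked in 1965 whether the number of edges in a first-passage geodesic, divided by the distance between its endpoints, converges. Their concavity argument gives this only after the weights are shifted by a constant outside an unknown countable set. We prove convergence, with no shift, for the Euclidean model of Howard and Newman in the plane, for every $\alpha>1$. More generally, every local statistic of the environment seen from the geodesic obeys a strong law of large numbers. The proof works in any dimension in which $\mathbb E|T_n-\mu n|$ is not $n^{o(1)}$. We continue the entropy reduction of Damron and Wang until only boundedly many pairs of endpoints remain. This lets us force geodesics with different statistics through a common shortcut, with a probability that does not decay with the scale.

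## 1. Introduction

Let $d\ge2$, $\alpha>1$, and let $Q$ be a Poisson process of intensity one in $\mathbb R^d$. In Euclidean first-passage percolation (FPP) [13], a path is a sequence $\gamma=(q_0,\dots,q_l)$ in $Q$, and its weight is
$$T(\gamma)=\sum_{i<l}|q_{i+1}-q_i|^\alpha .$$
Write $q(x)$ for the point of $Q$ nearest to $x$, and $T(x,y)$ for the least weight of a path from $q(x)$ to $q(y)$. The minimizer $M(x,y)$, called the geodesic, is almost surely unique [14, Proposition 1.1]. With $T_n=T(0,ne_1)$, subadditivity gives $T_n/n\to\mu\in(0,\infty)$.

The number of edges of $M(0,ne_1)$ is not subadditive, and it is natural to ask whether it too satisfies a law of large numbers. On the lattice this question goes back to Hammersley and Welsh [12]. Hoffman later asked the same about the empirical distribution of the weights along the geodesic (see [6]).

The classical approach [12, 16, 23] adds a constant $h$ to every weight. The time constant is concave in $h$, and the length converges at each $h$ where it is differentiable. This says nothing about a given model, and differentiability can fail when the weights have atoms [17, 24]. Bates [6] extended the approach to empirical measures, for generic weight distributions. Martin, Sly and Zhang [20] proved convergence of the environment seen from the geodesic in exponential last-passage percolation, using exact solvability. To our knowledge the question has remained open for Euclidean FPP for every $d$ and $\alpha$.

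We settle it for $d=2$. For $d\ge3$ we reduce it to a weak lower bound on fluctuations, which we do not prove. The argument uses rotational invariance and does not cover the lattice.

### 1.1. Background

Put $V_n=T_n-\mu n$. We use the following estimates.

**Theorem 1.1** ([14], Theorems 2.1 and 2.4 and (4.3)). *There are $\kappa_1,\kappa_2,c,C>0$ such that, for large $n$:*

1. *$\mathbb P(|T_n-\mathbb ET_n|>x\sqrt n)\le Ce^{-cx^{\kappa_1}}$ for $0\le x\le cn^{\kappa_2}$;*
2. *$0\le \mathbb EV_n\le C\sqrt n(\log n)^{1/\kappa_1}$;*
3. *with probability tending to one, $M(0,ne_1)$ stays within $n^{0.79}$ of the segment from $0$ to $ne_1$.*

To apply concentration to a piece of a geodesic, whose endpoints are random, one usually takes a union bound over endpoints and loses a power of $\log n$. **Entropy reduction** avoids most of this loss. Passage times with nearby endpoints differ by a quantity that lives on a smaller scale, so one pair of endpoints can represent a whole box. Following Alexander and Zygouras [2], Damron and Wang [10] made this idea inductive and replaced $\log n$ by any iterated logarithm.

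Our problem allows no unbounded loss at all, because the errors we must beat tend to zero at an unknown rate. We therefore run the reduction through all dyadic scales, starting from scales at which the fluctuations grow regularly.

Logarithm-free estimates of this kind were obtained by Alexander [1] under unproved hypotheses, and by Basu, Sidoravicius and Sly [4] for planar rotationally invariant models; see also [3, 5]. The use of record scales comes from [4]. For $d=2$, our Sections 4 and 5 are close to results there, and we give direct proofs.

The new part is Sections 6 and 7. It draws on the resampling method of van den Berg and Kesten [8]. It also draws on the way Gwynne and Miller [11] contradict extremality by forcing geodesics through prepared regions. The BK inequality was recently used in [15, 22] for a different differentiability problem, that of the planar limit shape.

**Notation.** We write $x=(x_1,x_\perp)\in\mathbb R\times\mathbb R^{d-1}$, $B(x,t)$ for a Euclidean ball, $\|\cdot\|_p$ for the $L^p$ norm, and $t_\pm$ for positive and negative parts. For a path $\gamma$ from $x$ to $y$, let $\Delta(\gamma)=y_1-x_1$ and $\Delta_\perp(\gamma)=y_\perp-x_\perp$. The *gain* of $\gamma$ is $\mu\Delta(\gamma)-T(\gamma)$. A single edge has gain at most a constant. The reduced time
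$$R(x,y)=T(x,y)-\mu(y_1-x_1)$$
satisfies the triangle inequality. Constants $c,C$ depend only on $d$, $\alpha$, and the $\varepsilon$ and $f$ introduced below. Further dependence is shown by a subscript.

## 2. Main results

An *observable* is a measurable function $f(q,q',Q)$ of a directed edge and the configuration with three properties:

- it is translation invariant;
- for some $\rho<\infty$, it depends on $Q$ only through the points within $\rho$ of $\{q,q'\}$;
- $|f|\le C(1+|q-q'|)$.

Let $f(\gamma)$ be the sum of $f$ over the edges of $\gamma$.

**Assumption 2.1.** For some $\varepsilon\in(0,1/2)$, $\ \limsup_{n\to\infty}n^{-\varepsilon}\,\mathbb E|V_n|=\infty$.

This holds for $d=2$, by Lemma 3.3.

**Theorem 2.2.** *Let $d=2$, or let $d\ge3$ and suppose Assumption 2.1 holds. For every $\alpha>1$ and every observable $f$ there is a constant $\nu(f)$ such that, as the integer $n$ tends to infinity,*
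$$\frac{f(M(0,ne_1))}{n}\to\nu(f)\quad\text{almost surely.}$$
*Almost surely, the same limit holds for every sequence of self-avoiding paths $\gamma_n$ from $q(0)$ to $q(ne_1)$ with $T(\gamma_n)/n\to\mu$.*

The choices $f=1$ and $f=|q-q'|$ give the number of edges and the Euclidean length. Hölder's inequality shows that $\nu(1)>0$. Hence the average of any bounded local function of $Q-q$ over the vertices $q$ of the geodesic also converges.

Call $f$ *tame* if $|f|\le|q-q'|^\alpha$, and $f=0$ when $|q-q'|>\rho$. For tame $f$ and $|h|\le1/2$, put $T^h(\gamma)=T(\gamma)+hf(\gamma)$, so that
$$(1-|h|)T\le T^h\le(1+|h|)T. \tag{2.1}$$
Minimizers of $T^h$ exist and are called *$h$-geodesics*. We break ties by a measurable rule. By the subadditive ergodic theorem, $T^h(0,ne_1)/n$ converges almost surely to a constant $\mu_f(h)$, which is concave in $h$.

**Theorem 2.3.** *Under the hypotheses of Theorem 2.2, $\mu_f$ is differentiable at $0$ for every tame $f$.*

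The proof has three steps.

- **Step 1 (Gains).** Along suitable scales, $T_n$ falls below $\mu n$ by the order of its fluctuations with probability bounded below.
- **Step 2 (Purity).** For small $h>0$, most pieces of a long $h$-geodesic collect $f$ at rate close to $\mu_f'(0+)$. For $h<0$ the rate is close to $\mu_f'(0-)$.
- **Step 3 (A common shortcut).** A block with a large gain attracts both geodesics. If the two rates differ, they must collect the gain on almost disjoint paths. The BK inequality then makes large gains rarer than Step 1 allows.

**Organization of the paper.** Section 3 collects basic estimates, and Section 4 carries out the entropy reduction. Sections 5, 6 and 7 contain the three steps. Section 7 ends with the deduction of Theorem 2.2.

## 3. Preliminary results

Since $T(x,y)\le|q(x)-q(y)|^\alpha$, the supremum of $T$ over a bounded set has all moments. By subadditivity, $\|T_m\|_p\le C_p(1+m)$. Combining this with Theorem 1.1 gives
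$$\|V_m\|_p\le C_p(1+m)^{2/3}\qquad(m\ge0,\ p\ge1). \tag{3.1}$$

A *free path* is a sequence whose interior points lie in $Q$ and whose two endpoints are arbitrary. Its weight is given by the same formula. If we view a path as a polygonal curve and cut it, we get free paths. Their total weight is at most the original weight, because $\alpha>1$.

Let $r=r(n)=n^{\varepsilon/(4\alpha)}$. Let $F_n$ be the event that, for all $x,y\in B(0,100n)$,
$$|x-q(x)|\le r\quad\text{and}\quad\big|T(x,y)-\mu|x-y|\big|\le n^{0.7}.$$

**Lemma 3.1.** *For every $p$, $\mathbb P(F_n^c)\le C_pn^{-p}$. For large $n$, the following hold on $F_n$.*

*(a) If a free path $\pi\subset B(0,100n)$ joins $x$ to $y$, then $T(x,y)\le T(\pi)+Cr^\alpha$.*

*(b) An edge of a geodesic or $h$-geodesic with an endpoint in $B(0,90n)$ has length at most $Cr$.*

*(c) If $x,y\in B(0,10n)$, then $M(x,y)\subset B(x,|x-y|+n^{0.8})$.*

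**Proof.** The probability bound follows from the Poisson void probabilities, (3.1) and a union bound over pairs of integer points.

For (a), cut a segment of length $\ell$ into parts of length at most $r$. The passage time between its ends is then at most $(\ell/r+1)(3r)^\alpha\le\ell^\alpha+Cr^\alpha$. Apply this to the first and last edges of $\pi$.

For (b), take an edge of length $\ell>Cr$. Go a distance $3r$ along it from the given endpoint, and insert the nearest Poisson point. The new weight is at most $(4r)^\alpha+(\ell-2r)^\alpha<\ell^\alpha$, and $f$ vanishes on all three edges. This uses only the configuration within $4r$ of the endpoint.

For (c), let $u$ be the first vertex outside the stated ball. By (b), $u\in B(0,100n)$. Then $F_n$ gives $T(x,u)>T(x,y)$, which is impossible. ∎

An *animal* is a finite connected subset of $\mathbb Z^d$ containing $0$.

**Lemma 3.2.** *Let $(Y_z)_{z\in\mathbb Z^d}$ be nonnegative and identically distributed, and independent on each coset of $10\mathbb Z^d$. Almost surely, for all large $J$, every animal $\mathcal A$ of size at most $J$ satisfies $\sum_{z\in\mathcal A}Y_z\le CJ\|Y_0\|_{2d}$.*

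**Proof.** For i.i.d. weights, Martin [19] proved that the largest weight of an animal of size $J$, divided by $J$, converges almost surely. The limit is at most $C\int_0^\infty\mathbb P(Y_0>t)^{1/d}dt\le C\|Y_0\|_{2d}$. Apply this on each coset, noting that $z\mapsto\lfloor z/10\rfloor$ maps animals to animals. ∎

For increasing events $A,A'$ of a Poisson process in a bounded region, the BK inequality [7] and the FKG inequality [18] state that
$$\mathbb P(A\circ A')\le\mathbb P(A)\mathbb P(A')\le\mathbb P(A\cap A').$$
Here $A\circ A'$ means that the configuration has two disjoint subsets, one in $A$ and one in $A'$.

The next lemma is in the spirit of [9, 21].

**Lemma 3.3.** *For $d=2$, Assumption 2.1 holds with $\varepsilon=0.07$.*

**Proof.** Let $s=1+n^{-0.92}$. The process $s^{-1}Q$ has intensity $s^2$, and its passage time from $0$ to $ne_1$ is $s^{-\alpha}T_{sn}$. Let $U$ be the $n^{0.8}$-neighborhood of the segment from $0$ to $ne_1$. By Theorem 1.1, with probability tending to one, the passage times in $Q$ and in $s^{-1}Q$ are unchanged when these processes are restricted to $U$.

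The laws of the two restrictions are at total variation distance at most $C(s^2-1)|U|^{1/2}\to0$. So the distance between the laws of $T_n$ and $s^{-\alpha}T_{sn}$ also tends to zero. If $\mathbb E|V_m|=O(m^{0.07})$, these variables concentrate within $n^{0.075}$ of $\mu n$ and $\mu ns^{1-\alpha}$ respectively. Those two numbers differ by at least $cn^{0.08}$, a contradiction. ∎

From now on Assumption 2.1 is in force.

## 4. Entropy reduction

Fix $k=\lceil20d/\varepsilon\rceil$ and put $\sigma(m)=\|V_m\|_k$. A sequence of pairs $(n,\psi)$ with $n\to\infty$ is *admissible* if $\psi=O(n^{2/3})$ and
$$\sigma(m)\le\psi\max\{(m/n)^\varepsilon,(m/n)^{3/4}\}\qquad\text{for all }m\ge1. \tag{4.1}$$
Taking $m=1$ gives $\psi\ge cn^\varepsilon$, so $r^\alpha=o(\psi)$. If $(n,\psi)$ satisfies (4.1), then so does $(sn,\max\{1,s\}^{3/4}\psi)$ for every $s>0$. The constants $c,C$ never depend on the admissible sequence, although the meaning of "large $n$" may.

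**Lemma 4.1.** *There is an admissible sequence with $\psi=4\sigma(n)$.*

**Proof.** By Assumption 2.1 there are arbitrarily large $n_0$ with $\sigma(m)m^{-\varepsilon}\le2\sigma(n_0)n_0^{-\varepsilon}$ for $1\le m\le n_0$. By (3.1) there is $n\ge n_0$ with $\sigma(m)m^{-3/4}\le2\sigma(n)n^{-3/4}$ for all $m\ge n_0$. This gives (4.1) for $m\ge n_0$. For $m\le n_0$,
$$\sigma(m)\le4\sigma(n)(n_0/n)^{3/4}(m/n_0)^\varepsilon\le4\sigma(n)(m/n)^\varepsilon.\qquad∎$$

Given an admissible sequence, put
$$W=\sqrt{n\psi}=o(n),\qquad D(K)=[-Kn,Kn]\times[-KW,KW]^{d-1}.$$
For $z=y-x$ with $z_1>0$, rotational invariance shows that $R(x,y)$ has the law of $V_{|z|}+\mu(|z|-z_1)$. Moreover,
$$\frac{|z_\perp|^2}{2|z|}\le|z|-z_1\le\frac{|z_\perp|^2}{2z_1}. \tag{4.2}$$

Let $[x]_j$ be $x$ rounded down to the grid $2^{-j}(n\mathbb Z\times W\mathbb Z^{d-1})$. We represent $x$ at level $j$ by one point behind it and one ahead of it:
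$$x^{j-}=[x]_j-2\cdot2^{-j}ne_1,\qquad x^{j+}=[x]_j+3\cdot2^{-j}ne_1.$$
The cost of doing so is
$$Z_j=\sup_{x\in D(K)}\max\{R(x^{j-},x),\,R(x,x^{j+}),\,0\}.$$
By the triangle inequality, for $x,y\in D(K)$,
$$R(x^{j-},y^{j+})-2Z_j\le R(x,y)\le R(x^{j+},y^{j-})+2Z_j. \tag{4.3}$$
For fixed $j$, the number of representatives is bounded as $n\to\infty$.

**Lemma 4.2.** *For large $n$ and $0\le j\le j_*:=\lfloor\log_2n\rfloor$, we have $\|Z_j\|_k\le C_K2^{-\varepsilon j/2}\psi$.*

**Proof.** We go down from $j_*$. At that level the representatives are at bounded distance from $x$. A union bound over unit cubes gives $\|Z_{j_*}\|_k\le C_Kn^{d/k}\le C_Kn^{-\varepsilon/2}\psi$.

For $j<j_*$, the difference $Z_j-Z_{j+1}$ is at most the largest value of $|R|$ over the pairs $(x^{j-},x^{(j+1)-})$ and $(x^{(j+1)+},x^{j+})$. There are at most $C_K2^{dj}$ such pairs. Each has displacement $z$ with $2^{-j}n\le z_1\le2^{1-j}n$ and $|z_\perp|\le C2^{-j}W$. By (4.1) and (4.2), each has $\|R\|_k\le C2^{-\varepsilon j}\psi$. Therefore
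$$\|Z_j\|_k\le\|Z_{j+1}\|_k+C_K2^{(d/k-\varepsilon)j}\psi,$$
and summing proves the lemma. ∎

For $0<\eta\le1$, define the following suprema over $x,y\in D(K)$:
$$\omega^+(\eta)=\sup\{R(x,y)_+:\ \eta n\le y_1-x_1\le K\eta n,\ |y_\perp-x_\perp|\le K\eta W\},$$
$$\omega^-(\eta)=\sup\{R(x,y)_-:\ y_1-x_1\le K\eta n\}.$$
With $c_0=\mu/240$, define also
$$X=\sup_{x\in D(1),\ y\in B(0,10n)}\Big[\mu|y_1-x_1|+c_0\frac{|y_\perp-x_\perp|^2}{n}-T(x,y)\Big].$$

**Lemma 4.3.** *For fixed $K,\eta$ and large $n$, $\ \|\omega^\pm(\eta)\|_k\le C_K\eta^{\varepsilon/2}\psi$. Also $\mathbb P(X>t\psi)\le Ct^{-(k-d)}$ for all $t>0$.*

**Proof.** Choose $j$ with $\eta/20<2^{-j}\le\eta/10$ and use (4.3). There are at most $C_K\eta^{-2d}$ pairs of representatives. For $\omega^+$, each pair has $\|R\|_k\le C_K\eta^\varepsilon\psi$. For $\omega^-$ we may assume $y_1\ge x_1$, and then each pair has $\|R_-\|_k\le C_K\eta^\varepsilon\psi$. Since $2d/k\le\varepsilon/2$, the first claim follows.

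For $X$, by reflection it suffices to treat $y_1\ge x_1$. Cover $B(0,10n)$ by the translates of $D(1)$ by $(i_1n,i_\perp W)$, where $i\in\mathbb Z^d$ and $|i_1|\le10$. For $y$ in translate $i$, use the lower bound in (4.3) with $j=0$, with the translated version of $Z_0$ at $y$. The vector $z=y^{0+}-x^{0-}$ has $|z|\le30n$. So (4.2) gives
$$\mu(|z|-z_1)\ge c_0|y_\perp-x_\perp|^2/n+c|i_\perp|^2\psi-C\psi .$$
The supremum over this translate is therefore at most $Y_i-c|i_\perp|^2\psi$, where $\|Y_i\|_k\le C\psi$. For $t\ge1$, this yields $\mathbb P(X>t\psi)\le C\sum_{i_\perp}(t+|i_\perp|^2)^{-k}\le Ct^{-(k-d)}$. ∎

We note one consequence. Let $m\le n$, and let $u$ be a vertex of $M(0,me_1)$. Then $T_m=T(0,u)+T(me_1,u)$. On $F_n$ the definition of $X$ applies to both terms, so
$$c_0|u_\perp|^2/n\le V_m+2X. \tag{4.4}$$

## 5. Gains with positive probability

**Proposition 5.1.** *There are $c_1,K_1>0$ and an admissible sequence $(m,\psi_0)$ with the following property. With probability at least $c_1$, some free path from $0$ to $me_1$ inside $\{|x_1|\le2m,\ |x_\perp|\le K_1\sqrt{m\psi_0}\}$ has gain at least $c_1\psi_0$.*

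Say that an admissible sequence $(n,\psi)$ is *gainless* if, for every $b\in(0,1)$,
$$\sup_{bn\le m\le n/b}\mathbb P(V_m\le-b\psi)\to0 .$$

**Lemma 5.2.** *Along a gainless sequence, $V_n/\psi\to0$ in probability.*

**Proof.** Suppose that $\mathbb P(V_n>\delta\psi)\ge\delta$ along a subsequence. Let $\eta<1/4$ and $n'=(1-2\eta)n$. Let $E(z)$ be the event that $R(x,y)\le\eta\psi$ for some $x\in z+D(\eta/2)$ and $y\in z+n'e_1+D(\eta/2)$. On $E(0)$, with $K=3d$,
$$R(-\eta ne_1,(1-\eta)ne_1)\le\eta\psi+2\omega^+(\eta/2).$$
The left side has the law of $V_n$. By Lemma 4.3 we can fix $\eta$ so that $\mathbb P(E(z))\le1-\delta/2$ for large $n$.

Fix a large integer $J$ and put $H=J^{15}$. Apply (4.1), Lemma 4.3 and (4.4) to the sequence $(Hn,H^{3/4}\psi)$. With probability at least $3/4$, the event $F_{Hn}$ holds, $V_{Hn'}\le H^{0.8}\psi$, and $M(0,Hn'e_1)\subset D(2H)$.

Next, with probability at least $3/4$ for large $n$,
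$$R(x,y)\ge c_0|y_\perp-x_\perp|^2/n-J^{-3}\psi \tag{5.1}$$
for all $x,y\in D(2H)$ with $n/4\le y_1-x_1\le2n$. To see this, use (4.2) and (4.3) with a fixed $j$. By Lemma 4.2, we can take $j$ so large that the error $2Z_j+C4^{-j}\psi$ is below $J^{-3}\psi/2$ with probability at least $0.9$. Then apply gainlessness to the boundedly many pairs of representatives.

Suppose all these events occur. Let $v_0$ and $v_H$ be the ends of the geodesic. For $0<i<H$, let $v_i$ be its first vertex with first coordinate at least $in'$. Each $v_i$ is within $o(\psi)$ of the plane $x_1=in'$, and
$$\sum_iR(v_i,v_{i+1})\le2H^{0.8}\psi .$$
Some run of $J$ consecutive steps therefore has total reduced time at most $2J^{-2}\psi$. By (5.1), each step in the run has reduced time at most $3J^{-2}\psi$. Also, the squares of the transverse displacements in the run sum to at most $CJ^{-2}W^2$. By Cauchy–Schwarz, the run moves at most $CJ^{-1/2}W$ transversally.

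If $J$ is large, there is thus $\zeta\in(\eta W/4)\mathbb Z^{d-1}$ such that $E((in',\zeta))$ holds for $J$ consecutive $i$. There are at most $C_\eta H^d$ choices of $\zeta$ and of the run. On $F_{Hn}$, Lemma 3.1(c) shows that $E(z)$ agrees with the same event defined from $Q\cap B(z,3n)$. These local events are independent for indices $20$ apart. Letting $n\to\infty$ gives
$$1/2\le C_\eta J^{15d}(1-\delta/2)^{\lfloor J/20\rfloor},$$
which is false for large $J$. ∎

**Lemma 5.3.** *Along a gainless sequence, $\sigma(n)=o(\psi)$.*

**Proof.** *Upper tail.* Fix an integer $L$ and cut the segment from $0$ to $ne_1$ into $L$ equal parts. Then $(V_n)_+$ is at most a sum of $L$ copies of $(V_{n/L})_+$. Compute each copy from the points of $Q$ within $2n/L$ of its starting point, and truncate it at $n$. By Lemma 3.1 this changes it by $o(1)$ in $L^k$.

The modified copies form five independent families. Rosenthal's inequality for nonnegative variables gives
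$$\|(V_n)_+\|_k\le CL\,\mathbb E(V_{n/L})_++CL^{1/k}\sigma(n/L)+o(1).$$
The first term is $o(\psi)$, by (4.1) and Lemma 5.2 applied to $(n/L,\psi)$. The second is at most $CL^{1/k-\varepsilon}\psi$. Since $L$ is arbitrary, $\|(V_n)_+\|_k=o(\psi)$.

*Lower tail.* Let $t\ge1$. Suppose that $F_n$ holds and $R(-ne_1/2,ne_1/2)\le-t\psi$. Follow the geodesic until its gain first reaches $t\psi/3$, and delete the next edge. For large $n$ this leaves two vertex-disjoint paths in $B(0,10n)$. Each has gain at least $t\psi/3$ and an endpoint in $D(1)$.

The existence of one such path is an increasing event, and it implies $X\ge t\psi/3$. By the BK inequality and Lemma 4.3, the event we started with has probability at most $Ct^{-2(k-d)}$. Now $2(k-d)>k$. Also $(V_n)_-\le\mu n$, so $F_n^c$ contributes $o(1)$ to the $k$th moment. Hence $((V_n)_-/\psi)^k$ is uniformly integrable. It tends to zero in probability, so $\|(V_n)_-\|_k=o(\psi)$. ∎

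**Proof of Proposition 5.1.** By Lemma 5.3, the sequence of Lemma 4.1 is not gainless. So there is $b>0$ such that, along a subsequence, some $m\in[bn,n/b]$ has $\mathbb P(V_m\le-b\psi)\ge b$. The pairs $(m,\psi_0)$ with $\psi_0=b^{-3/4}\psi$ are admissible.

Apply Lemma 3.1(c), Lemma 4.3 and (4.4) to these pairs, with $K_1$ large. With probability at least $b/2$, we have $V_m\le-b\psi$ and the geodesic lies in the stated region. Joining its ends to $0$ and $me_1$ costs $o(\psi_0)$ on $F_m$. ∎

## 6. Perturbed geodesics in a typical slab

Let $f$ be tame and put $a=\mu_f'(0+)$. Let $\Gamma$ be the $h$-geodesic from $0$ to $Ne_1$. Let $s$ be uniform on $[N/4,3N/4]$ and independent of $Q$. A *local subpath* is a subpath of $\Gamma$ with both endpoints in $\{|x_1-s|\le30n\}$.

**Proposition 6.1.** *There is a constant $C_*$ with the following property. Fix $\delta\in(0,1)$ and an admissible sequence. If $n$ is large, $0<h\le1/n$, and $N$ is large depending on $n,h,\delta$, then:*

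*(i) With probability at least $0.999$, every local subpath $\gamma$ has gain at most $C_*\psi$ and $|\Delta_\perp(\gamma)|\le C_*W$.*

*(ii) With probability at least $1-\delta$, the edges of $\Gamma$ meeting the planes $x_1=s\pm(20n+\rho)$ have length at most $r$, and every local subpath $\gamma$ satisfies*
$$|f(\gamma)-a\Delta(\gamma)|\le\delta n,\qquad\Delta(\gamma)\ge-\delta n. \tag{6.1}$$

**Proof.** Until we average over $s$, all estimates hold almost surely for large $N$.

*The skeleton.* View $\Gamma$ as a curve and let $u_0=q(0)$. Let $u_{j+1}$ be its first point after $u_j$ on the boundary of $u_j+[-n,n]\times[-KW,KW]^{d-1}$, or its last point if there is none. The constant $K$ is chosen below. This cuts $\Gamma$ into free paths $\pi_0,\dots,\pi_{J-1}$.

Put $\Delta_j=\Delta(\pi_j)$ and $R_j=T(\pi_j)-\mu\Delta_j$. By (2.1), $T(\Gamma)\le(1+5h)\mu N$, so
$$\sum_jR_j\le6\mu N/n. \tag{6.2}$$
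The *score* of a free path $\pi$ is $\mu|\Delta(\pi)|+c_0|\Delta_\perp(\pi)|^2/n-T(\pi)$. Let $\xi_j\ge0$ be the supremum of the scores of subcurves of $\pi_j$.

Tile space by cells that are translates of $[0,n)\times[0,KW)^{d-1}$. For a cell $z$, let $z^*$ be the closed union of the $3^d$ cells around it. Let $X_z$ be the supremum of the scores of free paths in $z^*$.

We can cover $z^*$ by $CK^{d-1}$ translates of $D(1)$, and always $X_z\le Cn$. So Lemmas 3.1 and 4.3 give $\|X_z\|_{4d}\le C'K\psi$ for large $n$, with $C'$ independent of $K$.

Let $\mathcal N_z$ be the largest number of free paths in $z^*$ that have disjoint sets of interior vertices and scores above $2C'K\psi$. The BK inequality gives $\mathbb P(\mathcal N_z\ge i)\le2^{-i}$. Hence $\|\mathcal N_zX_z\|_{2d}\le CK\psi$.

The cells containing the points $u_j$ lie in an animal $\mathcal A$ of size at most $CJ$. Since $\Gamma$ is self-avoiding, Lemma 3.2 gives
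$$\sum_j\xi_j\le2C'K\psi J+\sum_{z\in\mathcal A}\mathcal N_zX_z\le C''K\psi J.$$
Fix $K\ge1$ with $c_0K\ge2C''$.

Let $J_1$ count the pieces with $|\Delta_j|=n$. Let $J_2$ count the other pieces that end on a side face, so that $J\le J_1+J_2+1$. The score of $\pi_j$ is at most $\xi_j$. Summing this over $j$ and using (6.2), we get
$$2\mu\sum_j(\Delta_j)_-+C''K\psi J_2\le6\mu N/n+C''K\psi(J_1+1).$$
Also $nJ_1\le2N+2\sum_j(\Delta_j)_-$. Since $\psi=o(n)$, it follows that
$$J\le CN/n,\qquad\sum_j\big[(\Delta_j)_-+\xi_j+|R_j|\big]\le C\psi N/n. \tag{6.3}$$
For the last term we used (6.2) and $R_j\ge-\xi_j$.

*The rate of $f$.* Extend $f$ additively to subcurves by placing the value of each edge at its midpoint. Put $g(\pi)=f(\pi)-a\Delta(\pi)$. Concavity gives $\mu_f(h)\le\mu+ah$, while $T(\Gamma)\ge\mu N-o(N)$. Therefore
$$g(\Gamma)\le o(N). \tag{6.4}$$
We next show that $g$ is nearly nonnegative on every piece.

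Fix $\delta'>0$ and choose $h_0>0$ with $\mu_f(h_0)\ge\mu+(a-\delta')h_0$. Call a cell $z$ *good* if every path $\gamma$ in $z^*$ satisfies
$$T^{h_0}(\gamma)\ge\mu_f(h_0)\Delta(\gamma)-\delta'h_0n.$$
The probability of this tends to one. Indeed, $z^*$ has width $o(n)$. We may move the endpoints of $\gamma$ to points spaced $\eta n$ apart on one horizontal line. By (2.1), this costs at most $C\eta n$ on a translate of $F_n$. For the finitely many remaining pairs, use the definition of $\mu_f(h_0)$.

Let $\pi$ be a subcurve of $\pi_j$. The two other parts of $\pi_j$ each have gain at most $\xi_j$, so
$$T(\pi)-\mu\Delta(\pi)\le R_j+2\xi_j,\qquad2\mu\Delta(\pi)_-\le R_j+3\xi_j. \tag{6.5}$$
Suppose $u_j$ lies in a good cell. The defining inequality then holds for $\pi$ up to an additive constant, since an end segment of length $\ell$ has $\ell^\alpha\ge\mu_f(h_0)\ell-C$. Thus $g(\pi)\ge-\theta_j$, where
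$$\theta_j=3\delta'n+(|R_j|+2\xi_j+C)/h_0 .$$
If $u_j$ lies in a bad cell, the same bound holds with $\theta_j=C(T(\pi_j)+\xi_j+1)$.

By Lemma 3.2, for large $n$ the animal $\mathcal A$ contains at most $\delta'N/n$ bad cells. At each level of $x_1$, the sequence $(u_j)$ makes at most one more forward crossing than backward crossings. Integrating over the levels within $n$ of a bad cell gives
$$\sum_{j:\ u_j\text{ in a bad cell}}(\Delta_j)_+\le3\delta'N+\sum_j(\Delta_j)_- .$$
Together with (6.3), this shows that $\sum_j\theta_j\le C\delta'N$ for large $n$.

By additivity, every subcurve $\pi$ of $\pi_j$ satisfies $|g(\pi)|\le\beta_j:=g(\pi_j)+2\theta_j$. By (6.4),
$$\sum_j\beta_j\le C\delta'N. \tag{6.6}$$

*Averaging over $s$.* Let $\mathcal J$ be the set of $j$ with $(u_j)_1\in[s-32n,s+32n)$. Given $Q$, each $j$ belongs to $\mathcal J$ with probability at most $128n/N$.

By (6.3), with probability at least $1-C\psi/n$, the sequence $(u_j)$ crosses neither level $s\pm32n$ backward. In that case $\mathcal J$ is an interval, and every local subpath is made of subcurves of the pieces $\pi_j$ with $j\in\mathcal J$.

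Markov's inequality applied to $|\mathcal J|$ and $\sum_{\mathcal J}\xi_j$ now gives (i). Applied to (6.5) and (6.6), with $\delta'=c\delta^2$, it gives (6.1) with probability at least $1-\delta/2$. Finally, the edges of $\Gamma$ longer than $r$ have total length at most $r^{1-\alpha}T(\Gamma)$. They meet the two planes with probability $O(r^{1-\alpha})$. This proves (ii). ∎

## 7. Proofs of the main theorems

Let $f$ be tame, and put $a^\pm=\mu_{\pm f}'(0+)$. Theorem 2.3 says that $a^++a^-=0$. In Sections 7.1–7.3 we assume otherwise and reach a contradiction.

Take $(m,\psi_0)$ from Proposition 5.1. For a large integer $L$, we work with the admissible sequence
$$n=Lm,\qquad\psi=L^{3/4}\psi_0.$$
The parameters are chosen in this order: $L$ large, $\eta$ small, $\delta$ small, $m$ large, $h\le1/n$ small and positive, $N$ large. Constants $C$ depend on none of them. Put
$$S=\{|x_1|\le20n\},\quad D=D(2),\quad D'=D(3),\quad x_*=-4ne_1,\quad y_*=4ne_1.$$
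On paths of weight $O(n)$, the weights $T^h$ and $T$ differ by $O(1)$. We absorb such errors into $C\psi$.

### 7.1. Two environments with a common slab

For each sign, take an independent copy $(Q^\pm,s^\pm,\Gamma^\pm)$ of the objects in Section 6, for the observable $\pm f$. We describe the construction for one sign and mostly omit the superscript.

Let $x$ be the last vertex of $\Gamma$ before it first enters $\{x_1\ge s-20n-\rho\}$. Let $y$ be the first vertex after its last visit to $\{x_1\le s+20n+\rho\}$. Translate the environment, together with the source and the target, by $-(s,x_\perp)$. In the new coordinates put
$$b=T^h(\Gamma\text{ up to }x)-\mu x_1,\qquad b'=T^h(\Gamma\text{ from }y)+\mu y_1.$$

Let $\tilde P$ be a new Poisson process on $\mathbb R^d$, the same for both signs. Let $P$ be obtained from $\tilde P$ by resampling it in $D$. Let $\mathcal F$ be generated by everything except the new sample $P\cap D$.

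Write $\Theta_0$ for the $h$-passage time from source to target. Write $\tilde\Theta$ and $\Theta$ for its values after the configuration in $S$ is replaced by $\tilde P\cap S$ and $P\cap S$, respectively.

The translation vector is independent of $\tilde P$ and $P$. So, after translating back, either replacement is an ordinary resampling of the slab. This has two consequences:

- the pair $(\Theta_0,\tilde\Theta)$ is exchangeable;
- Proposition 6.1 applies to the $h$-geodesic that realizes $\Theta$.

Let $\mathcal C$ be the increasing event that every $w\in D'$ is joined from $x_*$, and to $y_*$, by free paths in $B(0,50n)$ of gain at least $-C\psi$. By the bound on $\omega^+(1)$ in Lemma 4.3, with $K=7d$, we can fix $C$ so that $\mathbb P(\mathcal C)\ge0.999$.

**Lemma 7.1.** *There is $\Omega_1\in\mathcal F$ with $\mathbb P(\Omega_1)\ge0.96$ on which $\tilde P\in F_n\cap\mathcal C$ and, for both signs:*

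*(a) the points nearest to the source and the target do not depend on the configuration in $S$;*

*(b) there are paths from $x$ to $q(x_*)$ and from $q(y_*)$ to $y$ of gain at least $-C\psi$, whose vertices other than $x,y$ lie in $\tilde P\cap S\setminus D'$;*

*(c) $\tilde\Theta\ge b+b'-C\psi$.*

**Proof.** Property (a) has probability tending to one as $N\to\infty$. Suppose the conclusions of Proposition 6.1 hold for $\Gamma$. Then $x$ and $y$ are within $r+\rho$ of $S$, $|y_\perp|\le C_*W$, and
$$\Theta_0\ge b+b'-C\psi. \tag{7.1}$$

Consider the segment from $(-20n+r)e_1$ to $x_*$ and the segment from $y_*$ to $(20n-r,y_\perp)$. Their lengths exceed their horizontal extents by at most $C\psi$. Cut them into intervals whose lengths $\ell_i$ lie between $1/40$ and $1/10$ of the smaller of $n$ and the distance from the interval to $\partial S$.

These lengths grow geometrically from order $r$ to order $n$. By (4.1), $\sum_i\sigma(\ell_i)\le C\psi$. By Lemma 3.1(c) at the scales $\ell_i$, the geodesics of $\tilde P$ across the intervals stay in $S\setminus D'$, except with probability $O(1/r)$. Attaching $x$ and $y$ costs at most $2(4r)^\alpha=o(\psi)$.

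So, by Markov's inequality, for one sign and a suitable $C$, the statements (a), (b), (7.1) and $\tilde P\in F_n\cap\mathcal C$ hold together with probability at least $0.99$. They imply
$$\tilde\Theta\le b+b'+C\psi\le\Theta_0+C\psi .$$
By exchangeability, $\tilde\Theta\ge\Theta_0-C\psi$ with probability at least $0.99$. With (7.1), this gives (c). ∎

### 7.2. A large gain occurs twice

In this subsection $R$, $M$ and $\omega^-$ refer to the process $P$, and $\omega^-$ is taken with $K=6$. Let
$$G=\max_{w,w'\in P\cap D'}\big(-R(w,w')\big).$$
Given $\mathcal F$, this is an increasing function of $P\cap D$. Let $\Omega_2$ be the event that:

1. $P\in F_n$ and $\omega^-(\eta)\le\psi$;
2. for both signs, the $h$-geodesic realizing $\Theta$ satisfies (6.1), with $\pm f$ and $a^\pm$;
3. for all $u,u'\in P\cap D$, the only self-avoiding path in $P$ from $u$ to $u'$ of weight at most $(1+4h)T(u,u')$ is $M(u,u')$.

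For fixed $n$, the probability of condition 3 tends to one as $h\to0$. Indeed, geodesics are unique, and only finitely many self-avoiding paths from $u$ have weight below a given bound. This is where the absence of ties enters.

By Lemmas 3.1 and 4.3 and Proposition 6.1, we can therefore make $\mathbb P(\Omega_2^c)$ as small as we like after fixing $L$. We also require
$$\delta\max\{1,\,2/|a^++a^-|\}\le\eta. \tag{7.2}$$

**Lemma 7.2.** *There is a constant $A\ge6$, independent of $L$, with the following property. On $\Omega_1\cap\Omega_2\cap\{P\in\mathcal C\}$, if $t\ge4A$ and $G\ge t\psi$, then $P\cap D$ belongs to*
$$\{G\ge(t-A)\psi\}\circ\{G\ge t\psi/3\}.$$

**Proof.** *Each geodesic collects the gain.* Fix a sign, and let $\Gamma'$ be the $h$-geodesic realizing $\Theta$. By Lemma 3.1(c), geodesics of $P$ or $\tilde P$ between points of $B(0,5n)$ lie in $S$. Concatenate the old initial and final parts of $\Gamma$, the paths in Lemma 7.1(b), the connections given by $\mathcal C$, and the path realizing $G$. This shows that
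$$\Theta\le b+b'-G+C\psi. \tag{7.3}$$

If $\Gamma'$ had no vertex in $D'$, it would be available with the same weight in the environment built from $\tilde P$. For $A$ large this contradicts Lemma 7.1(c) and (7.3). So let $w$ and $w'$ be its first and last vertices in $D'$.

By Lemma 3.1(b), both are within $Cr$ of $\partial D'$, and hence farther than $\rho$ from $D$. The parts of $\Gamma'$ up to $w$ and from $w'$ are thus available in the environment built from $\tilde P$, with the same $h$-weights. Call these weights $p$ and $p'$.

In that environment, continue the first part from $w$ to $q(y_*)$, then to $y$, and then to the target. This gives $\tilde\Theta\le p-\mu w_1+b'+C\psi$. By Lemma 7.1(c), $p-\mu w_1\ge b-C\psi$. Symmetrically, $p'+\mu w'_1\ge b'-C\psi$. Subtract these two bounds from (7.3). For a suitable $A$, the part $\gamma^\pm$ of $\Gamma'$ from $w$ to $w'$ then satisfies
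$$\text{gain of }\gamma^\pm\ \ge\ G-A\psi. \tag{7.4}$$

In particular, $\gamma^\pm$ has weight at most $6\mu n$. By $F_n$ and Lemma 3.1(b), it cannot leave $B(0,15n)$. So it is a path in $P$, and the values of $f$ along it are determined by $P$.

*The two paths overlap little.* If $\gamma^+$ and $\gamma^-$ have no common vertex in $D$, then (7.4) proves the lemma. Otherwise, let $u$ and $u'$ be the first and last such vertices along $\gamma^-$. By (2.1) and condition 3, both paths follow $M(u,u')$ between these vertices.

If they follow it in opposite directions, (6.1) gives $|u'_1-u_1|\le\delta n$. If they follow it in the same direction, add the two versions of (6.1) to get
$$|a^++a^-|\,|u'_1-u_1|\le2\delta n.$$
In either case $|u'_1-u_1|\le\eta n$ by (7.2). By condition 1, $M(u,u')$ has gain at most $\psi$.

Remove this part and its two adjacent edges from $\gamma^-$. Two paths remain. They have endpoints in $D'$ and share no vertex in $D$ with $\gamma^+$. Their gains add up to at least $(t-A-2)\psi$, so one of them has gain at least $t\psi/3$. That path and $\gamma^+$ witness the disjoint occurrence. ∎

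### 7.3. Proof of Theorem 2.3

Put $\Phi(t)=\mathbb P(G\ge t\psi\mid\mathcal F)$. Since $G\le\omega^-(1)$, Lemma 4.3 lets us enlarge $A$, still independently of $L$, so that $\Phi(A)\le1/100$ with probability at least $0.99$.

Consider the translates of the event in Proposition 5.1 by $ime_1$, for $0\le i<L$. For large $L$ they depend only on $P\cap D$, because $W=L^{7/8}\sqrt{m\psi_0}$. By the FKG inequality, they all occur with conditional probability at least $c_1^L$. When they do and $P\in F_n$, Lemma 3.1(a) gives
$$G\ge c_1L\psi_0/2=t_*\psi,\qquad t_*:=c_1L^{1/4}/2 .$$

Choose the remaining parameters so that $\mathbb P(\Omega_2^c)\le c_1^L/800$. By Markov's inequality, there is a subset of $\Omega_1$ of positive probability on which
$$\Phi(A)\le\tfrac1{100},\qquad\mathbb P(P\in\mathcal C\mid\mathcal F)\ge\tfrac12,\qquad\mathbb P(\Omega_2^c\mid\mathcal F)\le c_1^L/8.$$
Fix an outcome in it. Then $\Phi(t)\ge c_1^L/2$ for $t\le t_*$.

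Now apply FKG, Lemma 7.2 and BK to the Poisson process $P\cap D$. For $4A\le t\le t_*$,
$$\tfrac12\Phi(t)\le\mathbb P(G\ge t\psi,\ P\in\mathcal C\mid\mathcal F)\le\Phi(t-A)\,\Phi(t/3)+\tfrac14\Phi(t).$$
The function $I(t)=-\log(4\Phi(t))$ is nondecreasing and has $I(A)\ge1$. The last display says that
$$I(t)\ge I(t-A)+I(t/3)\qquad(4A\le t\le t_*).$$

Apply this at $t,t-A,t-2A,\dots$ for as long as the argument is at least $t/2$. We obtain $I(t)\ge\frac t{2A}I(t/6)$ for $8A\le t\le t_*$. Five iterations give $I(t_*)\ge ct_*^5$ when $L$ is large. Hence
$$cL^{5/4}\le I(t_*)\le L\log(1/c_1),$$
with $c>0$ independent of $L$. This fails for large $L$, and Theorem 2.3 follows. ∎

### 7.4. Proof of Theorem 2.2

Let $\gamma_n$ be as in the theorem. If $f$ is tame, then $T^h(0,ne_1)\le T(\gamma_n)+hf(\gamma_n)$. So almost surely, for all rational $h\in(0,1/2]$,
$$\frac{\mu_f(h)-\mu}h\le\liminf_n\frac{f(\gamma_n)}n\le\limsup_n\frac{f(\gamma_n)}n\le\frac{\mu-\mu_f(-h)}h .$$
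Theorem 2.3 gives convergence to $\mu_f'(0)$.

For a general observable $f$ and an integer $j\ge1$, the truncation $f\mathbf 1\{1/j\le|q-q'|\le j\}$ is a constant multiple of a tame observable. Edges longer than $j$ contribute at most $Cj^{1-\alpha}T(\gamma_n)$ in absolute value. It remains to bound the number $s_j$ of edges of $\gamma_n$ shorter than $1/j$.

For a unit cube $z$, let $Y_z$ count the points of $Q$ in $z$ that have another point of $Q$ within $1/j$. Then $\varepsilon_j:=\|Y_z\|_{2d}\to0$ as $j\to\infty$. Let $\ell_n$ be the Euclidean length of $\gamma_n$. For large $n$, the cubes met by $\gamma_n$ lie in an animal of size at most $C\ell_n$. So Lemma 3.2 gives $s_j\le C\varepsilon_j\ell_n$ for large $n$.

Choose $j_0$ with $C\varepsilon_{j_0}\le1/2$. Since $\ell_n\le s_{j_0}+j_0^{\alpha-1}T(\gamma_n)$, we get $\ell_n\le Cn$ for large $n$. The truncation error divided by $n$ thus has upper limit at most $C(j^{1-\alpha}+\varepsilon_j)$. Letting $j\to\infty$ completes the proof. ∎
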